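\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bB}{\mathbf B}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{proof}{\noindent{\bf proof:}}{\hfill$\square$\par\medskip}

\title{Exponentially long stability of small amplitude Breathers\\
in the continuum Klein-Gordon model}
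\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the continuum limit of the Klein-Gordon chain, small Breathers generically
cease to be exact solutions. They survive as slowly radiating objects, known as
oscillons, whose lifetime is predicted to be exponentially long in the inverse
of the amplitude $\eps$.

We prove this prediction for odd analytic nonlinearities $u^3-gu^5+\dots$ with
$g>3/10$. Every datum in a ball of the energy space, centered at the oscillon
and of radius a fixed power of $\eps$, stays close to the oscillon up to times
$e^{\lambda/\eps}$, for any $\lambda<2\sqrt2\,\pi$. This is the exponent given
by the radiation mechanism of Segur and Kruskal. No symmetry, decay or
additional smoothness is required of the perturbation.
\end{abstract}

\section{Introduction and statement of the results}

We consider the Klein-Gordon equation
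\begin{equation}\label{e.KG}
u_{tt}-u_{xx}+u=f(u)\ ,\qquad x\in\RR\ ,
\end{equation}
which is the limit $a\to\infty$, with $x=j/\sqrt a$, of the chain
$\ddot u_j+u_j-f(u_j)=a(u_{j+1}-2u_j+u_{j-1})$. It conserves the energy and the
momentum
\[
H=\int\Big[\tfrac12(u_t^2+u_x^2)+U(u)\Big]dx\ ,\qquad P=-\int u_tu_x\,dx\ ,
\]
where $U(u)=\frac12u^2-\int_0^uf$. We assume that $f$ is odd and real analytic
near the origin, with
\begin{equation}\label{e.f}
f(u)=u^3-gu^5+O(u^7)\ ,\qquad g>\tfrac3{10}\ .
\end{equation}
After a rescaling of $u$, this covers the potentials $\sqrt{1+u^2}-1$,
$\frac12\tanh^2u$ and $\frac12\log(1+u^2)$, for which $g=\frac32$,
$\frac{51}{80}$ and $1$. The borderline value $3/10$ is that of the sine-Gordon
nonlinearity $f_0(u)=u-\sin(\sqrt6u)/\sqrt6$.

The nonlinear stability of Breathers has mostly been studied at the opposite
end, $a\to0$, where they are exact solutions \cite{MA}. There Bambusi
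\cite{B96} proved stability over times exponentially long in a power of $1/a$.
Paleari and Penati \cite{PP} treated small amplitude Breathers of a mixed FPU-KG
chain, uniformly in its length, by means of a resonant normal form. Asymptotic
stability was obtained in \cite{B13} when the anharmonic part of the potential
vanishes to order eight. All these results use the narrowness of the phonon
band.

For \eqref{e.KG} the band is a half line, and it contains all the higher
harmonics of a small Breather. Segur and Kruskal \cite{SK} argued that such an
object, although it exists to all orders in its amplitude $\eps$, must radiate
at a rate exponentially small in $1/\eps$. For odd $f$ their mechanism gives a
wave of amplitude $e^{-\sqrt2\pi/\eps}$, up to powers of $\eps$, and therefore a
lifetime of the order of $e^{2\sqrt2\pi/\eps}$. Periodic solutions with
exponentially small tails were constructed by Lu \cite{Lu}, see also \cite{GS}.
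Gomide, Guardia, Seara and Zeng \cite{GGSZ} proved that for generic odd analytic
$f$ the tails are really present, and have the predicted size. A description of
all the possible small Breathers is given in \cite{KM}.

Cutting off the tails far away gives \emph{particular} long lived solutions of
finite energy. It does not explain why oscillons are observed, for which one
needs to control the nearby solutions as well. The approximation by the
nonlinear Schr\"odinger equation (NLS) does so on the time scale $\eps^{-2}$
\cite{KSM}, and in the integrable sine-Gordon case the Breather is stable for all
times \cite{MP}. To our knowledge, stability on the predicted time scale was not
known for any non integrable equation \eqref{e.KG}.

Let us give some notation. We write $\bu=(u,u_t)$ and denote by $\norm{\cdot}$
the norm of $H^1\times L^2$. Small data give global solutions, by the
conservation of $H$. Put $\omega=\sqrt{1-\eps^2}$. The \emph{oscillon} is the
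approximate solution $B_\eps(\omega t,x)$ constructed in
Proposition~\ref{p.osc}. It has the form
\[
B_\eps(\theta,x)=\sqrt{8/3}\;\eps\sech(\eps x)\cos\theta
+O\big(\eps^2e^{-\eps|x|/2}\big)\ .
\]
We set $\bB_\eps=(B_\eps,\omega\partial_\theta B_\eps)$, so that
$\norm{\bB_\eps}$ is of order $\eps^{1/2}$.

\begin{theorem}\label{t.main}
Assume \eqref{e.f} and fix $0<\alpha<\sqrt2\,\pi$. There exist a numerical
constant $m\ge1$ and $\eps_*(f,\alpha)>0$ such that the following holds for
$0<\eps<\eps_*$. Let $\bu$ be a solution of \eqref{e.KG}, let $T\ge1$, and put
\[
\delta:=\norm{\bu(0)-\bB_\eps(0,\cdot)}\ ,\qquad
\delta_T:=\delta+\sqrt T\,e^{-\alpha/\eps}\ .
\]
If $\delta_T\le\eps^{2m}$, then
\begin{equation}\label{e.main}
\inf_{\theta,\xi\in\RR}\norm{\bu(t)-\bB_\eps(\theta,\cdot-\xi)}\le\eps^{-m}\delta_T
\qquad\text{for all }|t|\le T\ .
\end{equation}
\end{theorem}

In particular, given $\lambda<2\sqrt2\,\pi$ and choosing $\alpha>\lambda/2$, all
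the data with $\delta\le\frac12\eps^{2m}$ stay within $\eps^m$ of the oscillon
for $|t|\le e^{\lambda/\eps}$. We prove more, namely that the perturbation leaves
the oscillon: its local energy is integrable over the whole time interval, see
Theorem~\ref{t.full}.

A first comment concerns the limits of the statement. In view of \cite{SK,GGSZ}
the exponent $2\sqrt2\,\pi$ should be optimal for generic $f$, but we prove only
the lower bound on the lifetime. We have not optimized $m$. The condition
$g>3/10$ excludes an internal mode close to the edge of the continuous spectrum.
For $g<3/10$, which includes the pure cubic equation, such a mode is expected and
the problem remains open. Finally, we use the conservation law of the momentum,
so the result does not apply to chains with finite $a$.

A second comment concerns the method. A normal form with a second invariant, as
in \cite{B96,PP}, cannot be pushed far here: two fast waves can resonate with
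four slow ones. The perturbation can therefore extract energy from the oscillon,
at a rate which is only polynomially small. We show that it can do so only while
it crosses the oscillon, and that it does not keep coming back. There are three
steps.
\begin{enumerate}
\item A virial identity bounds the time integral of the pressure of the
perturbation by its energy, up to an error localized at the oscillon.
\item The linearized equation has no internal mode and no threshold resonance,
so that the pressure controls this error. The sign of the relevant coefficient is
found by comparison with sine-Gordon.
\item The energy given by the oscillon to the perturbation is at most $O(\eps)$
times the integrated pressure. This is a quantitative Manley-Rowe relation.
\end{enumerate}
The factor $\eps$ in the last step closes the estimates, and replaces the missing
conservation law.

The virial functional is that of Kowalczyk, Martel and Mu\~noz \cite{KMM}. The
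idea of combining it with a smoothing estimate is taken from Cuccagna and Maeda
\cite{CM}. The effect of a quintic term on the threshold resonance of the cubic
NLS was studied in \cite{PKA}, and was used by Martel \cite{Ma} to prove the
asymptotic stability of cubic-quintic solitons. In \cite{CM,Ma} the background is
an exact solution, whose orbital stability is known beforehand. Here the
background is periodic in time and approximate, and orbital stability is the
thing to be proved.

The paper is organized as follows. Section~\ref{s.2} describes the oscillon and
the linearized equation. Section~\ref{s.3} contains the nonlinear argument. The
construction of the oscillon and the spectral estimate are deferred to the
Appendix.

\section{Background: the oscillon and its linearization}\label{s.2}

From now on $\eps$ is small, and $y=\eps x$, $\varrho=e^{-\alpha/\eps}$. We write
$a\lesssim b$ if $a\le Cb$ with $C$ depending only on $f$ and $\alpha$. We write
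$a\preceq b$ if $a\le\eps^{-K}b$, where $K$ denotes a numerical constant which
may change from line to line. We fix a smooth even function $0\le\chi\le1$, equal
to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\subsection{The family of oscillons}

For $z$ close to $1$ let $\omega_z=\sqrt{1-\eps^2z}$ and
$\phi_z(y)=\sqrt{8z/3}\,\sech(\sqrt z\,y)$, with $\phi=\phi_1$. We recall the
sine-Gordon Breather $\eps\Phi^0(\omega t,\eps x)$, where
\begin{equation}\label{e.SG}
\eps\Phi^0(\theta,y)=\frac4{\sqrt6}\arctan q\ ,\qquad
q=\frac\eps\omega\cos\theta\,\sech y\ .
\end{equation}

\begin{proposition}\label{p.osc}
For $z$ in a fixed neighborhood of $1$ there is a real analytic function
$B(\theta,x;z)=\eps\Phi(\theta,\eps x;z)$, even in $\theta$ and in $x$, with
$B(\theta+\pi,x;z)=-B(\theta,x;z)$, such that
\[
\Phi-\phi_z\cos\theta=O\big(\eps e^{-|y|/2}\big)\ ,\qquad
r:=\omega_z^2B_{\theta\theta}-B_{xx}+B-f(B)=O\big(\varrho e^{-|y|/2}\big)\ .
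\]
The same bounds hold for each derivative in $(\theta,y,z)$. Moreover, at $z=1$,
\begin{equation}\label{e.diff}
\Phi-\Phi^0=\tfrac{20}{27}\big(g-\tfrac3{10}\big)\eps^2(2-\sech^2y)\,\phi\cos\theta
+O\big(\eps^3e^{-|y|/2}\big)\ .
\end{equation}
\end{proposition}

The proof is in the Appendix. We set $B_\eps=B(\cdot,\cdot;1)$. Translations and
Lorentz boosts give a family with parameters $\bp=(\theta,\xi,z,v)$. With
$\gamma=(1-v^2)^{-1/2}$, put
\[
b(x)=B\big(\theta-\omega_z\gamma v(x-\xi),\gamma(x-\xi);z\big)\ ,\qquad
Y(\bp)=(\omega_z/\gamma,v,0,0)\ ,\qquad
\bB(\bp)=(b,Y^i\partial_ib)\ .
\]
Here $\partial_i$ is the derivative in the $i$-th parameter, and repeated indices
are summed. Let $X(\bu)=(u_2,u_{xx}-u+f(u))$ be the vector field of
\eqref{e.KG}. By Lorentz invariance
\begin{equation}\label{e.inv}
Y^i\partial_i\bB=X(\bB)+\mathbf r\ ,\qquad \mathbf r=(0,r)\ ,
\end{equation}
with $r$ evaluated at the same arguments as $B$. Each derivative of $b$ is
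$\preceq e^{-\eps|x-\xi|/3}$, and each derivative of $r$ is
$\preceq\varrho e^{-\eps|x-\xi|/3}$.

Let $\Omega(\mathbf a,\mathbf c)=\int(a_2c_1-a_1c_2)$ be the symplectic form. At
$z=1$, $v=0$, Proposition~\ref{p.osc} gives
\begin{equation}\label{e.gram}
\Omega(\partial_\theta\bB,\partial_z\bB)=-\tfrac43\eps+O(\eps^2)\ ,\qquad
\Omega(\partial_\xi\bB,\partial_v\bB)=-\tfrac83\eps+O(\eps^2)\ ,
\end{equation}
and the other pairs vanish by parity. We have $dH=-\Omega(X,\cdot)$, and
$dP=-\Omega(\partial_\xi\bB,\cdot)$ at $\bB$. Hence the Jacobian of
$(H(\bB),P(\bB))$ in $(z,v)$ is
$\eps\operatorname{diag}(\frac43,\frac83)+O(\eps^2)$ at $(1,0)$. Both functions
are independent of $\xi$, and by \eqref{e.inv} their $\theta$ derivatives are
$\preceq\varrho$. Thus, if $|z-1|+|v|\le\eps^K$ and $\bB_*=\bB(0,0,1,0)$,
\begin{equation}\label{e.zv}
|z-1|+|v|\preceq|H(\bB(\bp))-H(\bB_*)|+|P(\bB(\bp))-P(\bB_*)|+\varrho\ .
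\end{equation}

\subsection{The linearized equation}

Put
\[
V(t,x)=f'\big(B_\eps(\omega t,x)\big)\ ,\qquad \cL w=w_{tt}-w_{xx}+w-Vw\ .
\]
The potential $V$ has period $\pi/\omega$ in $t$, and is $O(\eps^2e^{-|y|})$ with
all its derivatives in $(t,y)$. Let $\bZ_i(t)=\partial_i\bB(\omega t,0,1,0)$, and
let $o[w]$ be the vector with components
\[
o_i(t)=\Omega\big((w,w_t)(t),\bZ_i(t)\big)\ ,\qquad i=\theta,\xi,z,v\ .
\]
We use the norms
\[
\norm F_1=\int\norm{F(\cdot,x)}_{L^2_t}\,dx\ ,\qquad
\norm w_\infty=\sup_x\norm{w(\cdot,x)}_{L^2_t}\ ,\qquad
\norm w_\loc=\sup_x\frac{\norm{w(\cdot,x)}_{L^2_t}}{\langle\eps x\rangle}\ .
\]

\begin{proposition}\label{p.res}
Let $\eta\ge0$ and $e^{-\eta t}w\in H^1(\RR^2)$, with $w$ compactly supported if
$\eta=0$. Then
\[
\norm{e^{-\eta t}w}_\loc\lesssim\eps^{-3}
\Big(\norm{e^{-\eta t}\cL w}_1+\norm{e^{-\eta t}o[w]}_{L^2_t}\Big)\ .
\]
The same bound holds for a finite energy Floquet solution of $\cL w=0$ with
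growth rate $\eta>0$, the $L^2_t$ norms being taken over one period.
\end{proposition}

The proof, which is the only place where $g>3/10$ is used, is in the Appendix.
We draw two consequences.

\begin{proposition}[Growth]\label{p.growth}
Let $\cL w=0$, $\bw=(w,w_t)$ and $1\le T\le\varrho^{-1/4}$. Then
\[
\sup_{t_0\le t\le t_0+T}\norm{\bw(t)}\preceq
T^{1/4}\norm{\bw(t_0)}+T^{3/2}|o[w](t_0)|\ .
\]
\end{proposition}

\begin{proof}
The initial phase plays no role, so let $t_0=0$, and put $\eta=1/T$. We
differentiate \eqref{e.inv} in the parameters and use that the linearized flow
preserves $\Omega$. With $e_i=-\int w\,\partial_ir$ this gives
\begin{equation}\label{e.odot}
\dot o_\theta=e_\theta\ ,\qquad \dot o_\xi=e_\xi\ ,\qquad
\dot o_z=\frac{\eps^2}{2\omega}o_\theta+e_z\ ,\qquad \dot o_v=-o_\xi+e_v\ .
\end{equation}
The monodromy operator is a compact perturbation of the free one, which is
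unitary. So its spectrum outside the unit circle consists of eigenvalues. For a
Floquet solution with growth rate $\eta'\ge\eta/2$, \eqref{e.odot} gives
$\norm{e^{-\eta't}o}_{L^2_t}\preceq\eta^{-2}\varrho\norm{e^{-\eta't}w}_\loc$ over
a period. By Proposition~\ref{p.res} such a solution vanishes. It follows that
$e^{-\eta t}\bw(t)$ decays exponentially as $t\to+\infty$.

Let $w^0$ be the free Klein-Gordon solution with the same data as $w$. In the
rest of the proof all functions are set to zero for $t<0$. We have
\[
\norm{e^{-\eta t}w^0}_\infty+\norm{e^{-\eta t}w^0_t}_\infty
\lesssim\eta^{-1/4}\norm{\bw(0)}\ .
\]
For the wave numbers $|k|\le\sqrt\eta$ this follows from the Cauchy-Schwarz
inequality. For the others it follows from Plancherel's theorem in $t$, the group
velocity being $\gtrsim\sqrt\eta$. Put $M=\norm{e^{-\eta t}w}_\loc$. By
\eqref{e.odot},
$\norm{e^{-\eta t}o[w]}_{L^2_t}\preceq\eta^{-3/2}|o(0)|+\eta^{-2}\varrho M$. We
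apply Proposition~\ref{p.res} to $w-w^0$, which satisfies $\cL(w-w^0)=Vw^0$, and
absorb the term $\eta^{-2}\varrho M$. The result is
\[
M\preceq T^{1/4}\norm{\bw(0)}+T^{3/2}|o(0)|\ .
\]
Finally, $\int(w_t^2+w_x^2+w^2-Vw^2)$ is equivalent to $\norm\bw^2$ and has
derivative $-\int V_tw^2$. Its variation on $[0,T]$ is thus $\preceq M^2$.
\end{proof}

The next estimate says that little energy is exchanged with a wave whose sources
are far from the oscillon.

\begin{proposition}[Energy exchange]\label{p.gain}
Let $A\ge\eps^{-K}$, with $K$ large enough. Let $w\in H^1(\RR^2)$ be real and
compactly supported, and let $\cL w=F^c+F^s$ with $F^c=0$ for $|x|\le A$. Then,
with an exponent $K'$ independent of $A$,
\[
\Big|\iint V_tw^2\,dx\,dt\Big|\le C\eps\norm{F^c}_1^2
+\eps^{-K'}\big(\norm{F^s}_1+\norm{o[w]}_{L^2_t}\big)^2\ .
\]
\end{proposition}

\begin{proof}
Put $S=Vw$, $F=F^c+F^s$ and
$\Gamma=\norm{F^c}_1+\norm{F^s}_1+\norm{o[w]}_{L^2_t}$. By
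Proposition~\ref{p.res}, $\norm w_\loc\lesssim\eps^{-3}\Gamma$. Let $(\lambda,k)$
be the variables dual to $(t,x)$, so that
\begin{equation}\label{e.four}
(1+k^2-\lambda^2)\hat w=\hat S+\hat F\ .
\end{equation}

\emph{High wave numbers.} For fixed $h\in(0,1)$ let $\Pi_h$ be the multiplier
$1-\chi(k/h)$. We claim that, with a constant depending on $h$,
\begin{equation}\label{e.smooth}
\norm{\langle\partial_t\rangle\Pi_hw}_\infty\lesssim\norm{\Pi_{h/2}(S+F)}_1\ .
\end{equation}
Since $w$ has compact support, we may divide \eqref{e.four} by
$1+k^2-\lambda^2-i0$. By Minkowski's inequality it is enough to check that the
kernel in $x$ of $(1-\chi(k/h))/(1+k^2-\lambda^2-i0)$ is
$O(\langle\lambda\rangle^{-1})$. If $|\lambda^2-1|\ge h^2/4$, this holds because
the Green function is bounded by $|\lambda^2-1|^{-1/2}$ and $\Pi_h$ is bounded on
$L^\infty$. Otherwise the symbol is uniformly integrable in $k$.

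Looking at the supports in $k$, we have
\[
\Pi_hS=\Pi_h\big(V\,\Pi_{h/4}w\big)+\Pi_h\big((\Pi_{h/4}V)(1-\Pi_{h/4})w\big)\ .
\]
Now $\int\sup_t|V|\,dx\lesssim\eps$, and
$\int\langle x\rangle\sup_t|\Pi_{h/4}V|\,dx\lesssim\eps^5$, because $V$ is a smooth
localized function of $\eps x$. Hence \eqref{e.smooth} gives
\[
\norm{\Pi_hS}_1\lesssim\eps\norm{\Pi_{h/8}S}_1+\eps\norm F_1+\eps^5\norm w_\loc\ .
\]
We iterate four times and use $\norm S_1\lesssim\eps\norm w_\loc$. This yields
\begin{equation}\label{e.high}
\norm{\Pi_{1/4}S}_1\lesssim\eps\Gamma\ ,\qquad
\norm{\langle\partial_t\rangle\Pi_{1/2}w}_\infty\lesssim\Gamma\ .
\end{equation}

\emph{The cancellation.} Let $l(\lambda)$ be the odd $2\omega$-periodic function
equal to $\lambda$ for $\omega<|\lambda|<2\omega$. The multiplier $il(\lambda)$ is
real and skew-adjoint. It commutes with $V$, whose frequencies are multiples of
$2\omega$. So it contributes nothing to the scalar product below, and
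\[
\iint V_tw^2=-2\langle S,w_t\rangle=-2\langle S,\mathcal Mw\rangle\ ,
\]
where $\mathcal M$ is the multiplier $i(\lambda-l(\lambda))$. By \eqref{e.high},
\[
|\langle S,\mathcal M\Pi_{1/2}w\rangle|
=|\langle\Pi_{1/4}S,\mathcal M\Pi_{1/2}w\rangle|\lesssim\eps\Gamma^2\ .
\]
For the remaining part, \eqref{e.four} gives
$\mathcal M(1-\Pi_{1/2})w=\mathcal T(S+F)$, where $\mathcal T$ has symbol
\[
\frac{i(\lambda-l(\lambda))\,\chi(2k)}{1+k^2-\lambda^2}\ .
\]
On its support $|k|\le1$, and either $|\lambda|\le\omega$ or
$|\lambda|\ge2\omega$. The denominator is at least $\eps^2$ in the first case, and
of size $\lambda^2$ in the second. So $\mathcal T$ is bounded, real and
skew-adjoint, and $\langle S,\mathcal TS\rangle=0$. Two integrations by parts in
$k$ show that its kernel in $x$ is $\preceq\langle x\rangle^{-2}$, uniformly in
$\lambda$. Since $\norm{\langle x\rangle^2S}_1\preceq\Gamma$, we get
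\[
|\langle S,\mathcal TF\rangle|\preceq\Gamma\norm{F^s}_1+A^{-2}\Gamma\norm{F^c}_1\ .
\]
The claim follows from Young's inequality and the size of $A$.
\end{proof}

\section{Stability of the oscillon}\label{s.3}

We fix three scales,
\[
A=\eps^{-K_1}\ ,\qquad\tau=A^3\ ,\qquad\delta_*=\tau^{-4}\ .
\]
They are the width of the virial weight, the length of a time window, and the a
priori size of the perturbation. None of the exponents $K$ below depends on
$K_1$. We choose the numerical constant $K_1$ so large that each factor
$\eps^{-K}$ is at most $A^{1/4}$.

\begin{theorem}\label{t.full}
Let $\delta_T\le\tau^{-10}$. Then on $[0,T]$ one can write
$\bu=\bB(\bp(t))+\bw(t)$, where $\bw=(w,w_2)$ satisfies
\[
\norm\bw+|z-1|+|v|\preceq\tau^4\delta_T\ ,\qquad
\int_0^T\!\!\int e^{-2|x-\xi(t)|/A}\big(w^2+w_x^2+w_2^2\big)\,dx\,dt
\le\tau^{10}\delta_T^2\ .
\]
\end{theorem}

Theorem~\ref{t.main} follows with $m=15K_1$, that is $\eps^{-m}=\tau^5$, using time
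reversal for $t<0$. The rest of the Section is the proof of Theorem~\ref{t.full}.

\subsection{Modulation}

By \eqref{e.gram} and the Implicit Function Theorem, a solution within distance
$\eps^K$ of the family can be written as
\begin{equation}\label{e.orth}
\bu=\bB(\bp)+\bw\ ,\qquad\Omega(\bw,\partial_i\bB(\bp))=0\quad\text{for all }i\ ,
\end{equation}
with $\bp$ of class $C^1$ in time. At $t=0$ we have
$\norm\bw+|z-1|+|v|\preceq\delta$. Let $[0,T_1]\subset[0,T]$ be the largest
interval on which
\begin{equation}\label{e.boot}
\norm\bw+|z-1|+|v|\le\delta_*\ .
\end{equation}
We work on this interval. With $\nu=\dot\bp-Y(\bp)$, the equation is
\begin{equation}\label{e.w}
\dot\bw=\big(w_2,\ w_{xx}-w+f(b+w)-f(b)\big)+\mathbf a\ ,\qquad
\mathbf a=-\mathbf r-\nu^i\partial_i\bB\ .
\end{equation}
In this and in the next subsection $x$ is measured from $\xi(t)$. Put
$\zeta=e^{-|x|/A}$ and
\[
\ell^2=\int e^{-\eps|x|/3}w^2\ ,\qquad
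\cE=\int\zeta^2(w^2+w_x^2+w_2^2)\ ,\qquad
\cP=\frac1A\int_{|x|\le3A}\Big(w_x^2+\frac{w^2}{A^2}\Big)+\frac{\cE}{A^4}\ .
\]
The quantity $\cP$ plays the role of the pressure.

We differentiate \eqref{e.orth} in time and \eqref{e.inv} in $\bp$. The terms
containing the linearized vector field cancel, and the term
$(\partial_jY^i)\Omega(\bw,\partial_i\bB)$ vanishes. With
$\mathbf N=(0,f(b+w)-f(b)-f'(b)w)$, what is left is
\[
\nu^i\big[\Omega(\partial_i\bB,\partial_j\bB)-\Omega(\bw,\partial_i\partial_j\bB)\big]
=\Omega(\mathbf N-\mathbf r,\partial_j\bB)+\Omega(\bw,\partial_j\mathbf r)\ .
\]
Therefore
\begin{equation}\label{e.nu}
|\nu|\preceq\ell^2+\varrho\lesssim\delta_*\cE^{1/2}+\varrho\ .
\end{equation}

\subsection{Energy and virial estimates}

The identities of this subsection are extended to finite energy solutions by the
usual regularization. Let $Q=H(\bB+\bw)-H(\bB)-dH(\bB)\bw$. Since $b$ and $w$ are
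uniformly small, $\frac14\norm\bw^2\le Q\le\norm\bw^2$.

\begin{lemma}\label{l.vir}
One has
\begin{equation}\label{e.Q}
\Big|\dot Q+\frac12\int\partial_t\big(f'(b)\big)w^2\Big|
\le\tau^{-2}\cE+\tau^3\varrho^2\ .
\end{equation}
Moreover, there is a functional $I$, with $|I|\lesssim\norm\bw^2$, such that
\begin{equation}\label{e.vir}
\cP\lesssim\dot I+CA^{-1}\ell^2+C\tau^3\varrho^2\ .
\end{equation}
\end{lemma}

\begin{proof}
Call negligible any term which is $\preceq\delta_*\cE+\varrho\,\cE^{1/2}$. Such a
term is bounded by the right hand side of \eqref{e.Q}. By \eqref{e.nu}, the
integrals of $\mathbf a$ or $\mathbf a_x$ against $w$, $w_x$, $w_2$ are negligible.

At fixed $b$, the first term of \eqref{e.w} is the Hamiltonian field of $Q$. So
$\dot Q$ equals $-\int b_t[f(b+w)-f(b)-f'(b)w]$ plus negligible terms. The part of
this integral which is cubic in $w$ is negligible too, and \eqref{e.Q} follows.

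Let $\Theta(x)=A^{-1}\int_0^x\zeta^2$, so that $|\Theta|\le\min(1,|x|/A)$. Define
\[
I_1=\int\big(\Theta w_x+\tfrac12\Theta'w\big)w_2\ ,\qquad
I_2=\int\zeta^2ww_2\ ,\qquad D=\int\big((\zeta w)_x\big)^2\ .
\]
From $|\zeta w|^2\le2w(0)^2+2|x|D$ we get $w(0)^2\lesssim\ell^2+D$, by averaging
the analogous inequality over $|x|\le1$, and also
\begin{equation}\label{e.poinc}
\int_{|x|\le3A}\Big(w_x^2+\frac{w^2}{A^2}\Big)\lesssim D+\frac{w(0)^2}A\ ,\qquad
\int\zeta^2(w^2+w_x^2)\lesssim\frac{A^2}{\eps^4}D+\frac A{\eps^2}w(0)^2+\varrho^2\ .
\end{equation}
For the second bound we split at $|x|=A/\eps^2$, beyond which $\zeta\le\varrho$.

The free part of \eqref{e.w} contributes to $-\dot I_1$ the amount
\[
\int\Theta'w_x^2-\frac14\int\Theta'''w^2=\frac DA-\frac{w(0)^2}{A^2}\ .
\]
The motion of the weights gives negligible terms, because
$|\dot\xi|\preceq\delta_*$. We write $f(b+w)-f(b)=f(w)+\mathcal N$. The term $f(w)$
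contributes $\int\Theta'(\int_0^wf-\frac12wf(w))$, which is negligible. Next,
$|\mathcal N|\lesssim\eps e^{-\eps|x|/2}|w|$, so the contribution of $\mathcal N$
is bounded by
\[
\frac CA\int e^{-\eps|x|/3}\big(|w_x|+|w|\big)|w|\le\frac D{4A}+\frac CA\ell^2\ .
\]
Up to negligible terms we thus have
\[
-\dot I_1\ge\frac D{2A}-\frac CA\ell^2\ ,\qquad
\dot I_2\ge\int\zeta^2w_2^2-C\int\zeta^2(w^2+w_x^2)\ .
\]
Take $I=-I_1+A^{-4}I_2$. By \eqref{e.poinc}, and again up to negligible terms,
\[
\dot I\ge\frac D{4A}+\frac1{A^4}\int\zeta^2w_2^2-\frac CA\ell^2-C\varrho^2\ .
\]
The first two terms on the right bound a multiple of $\cP$, up to
$C(A^{-2}\ell^2+\varrho^2)$. Finally $\tau^{-2}\cE\le A^{-2}\cP$ is absorbed.
\end{proof}

\subsection{Estimates on a time window}

Fix a smooth even $\psi\ge0$, supported in $[-1,1]$ and nonincreasing on $[0,1]$,
with $\sum_{j\in\mathbb Z}\psi(t-j)^2=1$. Put $\psi_j(t)=\psi(t/\tau-j)$ and
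$J_j=[(j-1)\tau,(j+1)\tau]$. When $J_j\subset[0,T_1]$ we define
\[
P_j^2=\int\psi_j^2\,\cP\,dt\ ,\qquad
N_j^2=\tau^{-2}\int_{J_j}\cE\,dt+\tau^6\varrho^2\ .
\]

On a window we freeze the parameters, as follows. Given a time $t_0$, let $\bp'$
solve $\dot\bp'=Y(\bp')$ with $\bp'(t_0)=\bp(t_0)$. Let $b'$ be the corresponding
profile, and $\bw'=\bu-\bB(\bp')=(w',w'_t)$. After a translation of $t$ and $x$ we
may assume $\theta(t_0)=\omega t_0$ and $\xi(t_0)=0$. For $|t-t_0|\le2\tau$,
\eqref{e.boot} and \eqref{e.nu} give
\begin{equation}\label{e.freeze}
\norm{\bw'-\bw}\preceq\tau\Big|\int_{t_0}^t|\nu|\Big|\ ,\qquad
|\bp-(\omega t,0,1,0)|+|\bp'-(\omega t,0,1,0)|\preceq\tau\delta_*\ .
\end{equation}
In particular $\norm{\bw'}\le2\delta_*$, $|\xi|\le1$, and
\begin{equation}\label{e.wprime}
\cL w'=G:=f(b'+w')-f(b')-Vw'-r\ ,\qquad
|G|\preceq\tau\delta_*|w'|+\varrho e^{-\eps|x|/3}\ .
\end{equation}

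\begin{lemma}\label{l.short}
If $0\le t_0\le t\le\min(t_0+2\tau,T_1)$, then
$\norm{\bw(t)}^2\preceq\tau^{1/2}\norm{\bw(t_0)}^2+\tau^5\varrho^2$.
\end{lemma}

\begin{proof}
By \eqref{e.orth}, $|o[w'](t_0)|\preceq\delta_*\norm{\bw(t_0)}$.
Proposition~\ref{p.growth}, Duhamel's formula and \eqref{e.wprime} give, with
suprema over $[t_0,t]$,
\[
\sup\norm{\bw'}\preceq\tau^{1/4}\norm{\bw(t_0)}
+\tau^{5/2}\big(\tau\delta_*\sup\norm{\bw'}+\varrho\big)\ .
\]
By \eqref{e.nu} and \eqref{e.freeze},
$\norm{\bw-\bw'}\preceq\tau^2(\delta_*\sup\norm\bw+\varrho)$. Since
$\delta_*=\tau^{-4}$, the suprema on the right hand sides are absorbed.
\end{proof}

\begin{lemma}\label{l.window}
If $J_j\subset[0,T_1]$, then
\[
\int\psi_j^2\,\ell^2\,dt\preceq P_j^2+AN_j^2\ ,\qquad
\Big|\int\psi_j^2\,\dot Q\,dt\Big|\le C\eps P_j^2+\eps^{-K}AN_j^2\ .
\]
\end{lemma}

\begin{proof}
We freeze at $t_0=j\tau$. By \eqref{e.nu} and \eqref{e.freeze},
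\begin{equation}\label{e.close}
\Big(\int_{J_j}\norm{\bw'-\bw}^2dt\Big)^{1/2}\le
\eps^{-K}\Big(\tau^2\delta_*\Big(\int_{J_j}\cE\Big)^{1/2}+\tau^{5/2}\varrho\Big)
\lesssim N_j\ .
\end{equation}
Let $\chi_A=\chi(x/A)$ and $\tilde w=\psi_j\chi_Aw'$. Then
$\cL\tilde w=F^c+F^s$, with
\[
F^c=-\psi_j\big(2(\chi_A)_xw'_x+(\chi_A)_{xx}w'\big)\ ,\qquad
F^s=\chi_A\big(2\dot\psi_jw'_t+\ddot\psi_jw'+\psi_jG\big)\ .
\]
The term $F^c$ is supported in $A\le|x|\le2A$. The Cauchy-Schwarz inequality in
$x$, \eqref{e.wprime} and \eqref{e.close} give
\[
\norm{F^c}_1\lesssim P_j+N_j\ ,\qquad\norm{F^s}_1\lesssim A^{1/2}N_j\ .
\]
We also have $\norm{o[\tilde w]}_{L^2_t}\preceq N_j$. Indeed, in view of
\eqref{e.orth}, $o[\tilde w]$ comes from four sources:
\begin{itemize}
\item the difference $\bw'-\bw$, bounded by \eqref{e.close};
\item the difference $\bZ_i-\partial_i\bB(\bp)$, which is localized and
$\preceq\tau\delta_*$;
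\item the derivative $\dot\psi_j$, which is $O(\tau^{-1})$;
\item the region $|x|\ge A$, where $\bZ_i$ is smaller than $\varrho$.
\end{itemize}
Proposition~\ref{p.res} now gives $\norm{\tilde w}_\loc^2\preceq P_j^2+AN_j^2$.
Together with \eqref{e.close}, this is the first claim.

By Proposition~\ref{p.gain}, $\iint V_t\tilde w^2$ obeys the bound in the second
claim. In view of \eqref{e.Q}, it remains to compare this integral with
$\iint\psi_j^2\,\partial_t(f'(b))w^2$. We have
$|\partial_t(f'(b))-V_t|\preceq\tau\delta_*e^{-\eps|x|/3}$, so that replacing the
coefficient costs at most $N_j^2$. Replacing $w$ by $\chi_Aw'$ costs
$\preceq N_j(P_j+A^{1/2}N_j)$, by \eqref{e.close} and the first claim. Both errors
are admissible.
\end{proof}

\subsection{Proof of Theorem \ref{t.full}}

Put
\[
\cS=\sup_{[0,T_1]}\norm\bw^2\ ,\qquad\mathcal R=\tau^{-1}\cS+T\tau^6\varrho^2\ .
\]
If $T_1<2\tau$, all the estimates below follow from Lemma~\ref{l.short}. Otherwise
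let $n\ge1$ be such that $(n+1)\tau\le T_1$, and put $\Psi=\sum_{j=1}^n\psi_j^2$.
This function increases from $0$ to $1$ on $[0,\tau]$, equals $1$ on
$[\tau,n\tau]$, and decreases to $0$ on $[n\tau,(n+1)\tau]$. Define
\[
q_0=\int_0^\tau\dot\Psi\,Q\,dt\ ,\qquad
q_n=-\int_{n\tau}^{(n+1)\tau}\dot\Psi\,Q\,dt\ ,\qquad
\cK=\int\Psi\,\cP\,dt=\sum_{j=1}^nP_j^2\ .
\]
Thus $q_0$ and $q_n$ are averages of $Q$ over the first and the last interval.
Since $\cE\le A^4\cP$,
\begin{equation}\label{e.sumN}
\int_0^{(n+1)\tau}\cE\,dt\le A^4\cK+2\tau\cS\ ,\qquad
\sum_{j=1}^nN_j^2\lesssim A^{-2}\cK+\mathcal R\ .
\end{equation}

We multiply \eqref{e.vir} by $\Psi$, integrate, and use Lemma~\ref{l.window}:
\[
\cK\lesssim q_0+q_n+\eps^{-K}\big(A^{-1}\cK+\mathcal R\big)\ ,
\qquad\text{hence}\qquad
\cK\lesssim q_0+q_n+\eps^{-K}\mathcal R\ .
\]
On the other hand, by Lemma~\ref{l.window} and \eqref{e.sumN},
\[
q_n-q_0=\int\Psi\,\dot Q\,dt\le C\eps\,\cK+\eps^{-K}A\mathcal R\ .
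\]
Thanks to the factor $\eps$, these two inequalities give
\begin{equation}\label{e.avg}
q_n+\cK\lesssim q_0+\eps^{-K}A\mathcal R\ .
\end{equation}

We now pass from averages to suprema. The interval $[n\tau,(n+1)\tau]$ contains a
time at which $Q\le q_n$. Every $t\in[0,T_1]$ follows by at most $2\tau$ either
such a time, for some admissible $n$, or the time $0$. So Lemma~\ref{l.short}
gives
\[
q_0\preceq\tau^{1/2}\delta^2+\tau^5\varrho^2\ ,\qquad
\cS\preceq\tau^{1/2}\big(\delta^2+\max_{n\ge1}q_n\big)+\tau^5\varrho^2\ .
\]
Inserting \eqref{e.avg} we obtain
\[
\cS\preceq\tau\delta^2+A\tau^{-1/2}\cS+AT\tau^7\varrho^2\ .
\]
Since $A\tau^{-1/2}=A^{-1/2}$, the middle term is absorbed, and
$\cS\le\tau^8\delta_T^2$. By \eqref{e.sumN} and \eqref{e.avg}, with the largest
$n$, we also get $\int_0^{T_1}\cE\,dt\le\tau^{10}\delta_T^2$.

Finally, $H(\bu)$ and $P(\bu)$ are constant. They differ by $O(\norm\bw)$ from
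their values at $\bB(\bp)$, and by $O(\delta)$ from their values at $\bB_*$. So
\eqref{e.zv} gives
\[
\norm\bw+|z-1|+|v|\preceq\tau^4\delta_T\le\tau^{-6}\ .
\]
This improves \eqref{e.boot}, hence $T_1=T$. \hfill$\square$

\section{Appendix}

\subsection{Proof of Proposition \ref{p.osc}}

Choose $\sigma<\pi/2$ and $\beta\in(0,1)$ with $\sqrt8\,\sigma-\beta\sigma^2>\alpha$.
Let $\mathcal X$ be the Banach space of the series
$\Phi=\sum_{n\ge1\text{ odd}}\Phi_n(y)\cos n\theta$, with $\Phi_n$ even and
holomorphic for $|\im y|<\sigma$, with norm
\[
\sum_ne^n\sup_{|\im y|<\sigma}e^{|\re y|/2}|\Phi_n(y)|\ .
\]
For small $\eps$, the map
$N(\Phi)=\eps^{-3}f(\eps\Phi)=\Phi^3-g\eps^2\Phi^5+O(\eps^4)$ is holomorphic on any
fixed ball of $\mathcal X$. With $k_n^2=n^2\omega_z^2-1$, the equation $r=0$ reads
\[
(z-\partial_y^2)\Phi_1=N_1\ ,\qquad
(-\partial_x^2-k_n^2)\Phi_n=\eps^2N_n\quad(n\ge3)\ .
\]
For $3\le n\le10/\eps$ we use the approximate Green function
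\[
K_n(x)=-\frac{\sin(k_n|x|)}{2k_n}
+\frac{\sin(k_nx)}{2k_n}\operatorname{erf}\big(\sqrt{\beta\eps}\,x\big)\ .
\]
We let $z$ vary in a small complex disc around $1$, so that
$|\im k_n|\lesssim\eps$ and $\re k_n\ge\sqrt8-O(\eps^2)$. Then
$\int e^{\eps|x|/2}|K_n|\,dx\lesssim\eps^{-1/2}$, and
\[
(-\partial_x^2-k_n^2)K_n=\delta_0+E_n\ ,
\]
where $E_n$ is the sum of the two functions $e^{\pm ik_nx-\beta\eps x^2}$, each
multiplied by an affine function with bounded coefficients. We solve
\begin{equation}\label{e.fix}
\Phi_1=(z-\partial_y^2)^{-1}N_1\ ,\qquad
\Phi_n=\eps^2K_n*N_n\quad(3\le n\le10/\eps)\ ,\qquad
\Phi_n=0\quad(n>10/\eps)\ ,
\end{equation}
where the convolutions are taken in $x$.

Up to $O(\eps^{3/2})$, the right hand side is the map
$\Phi\mapsto(z-\partial_y^2)^{-1}(\Phi^3)_1\cos\theta$, which has the fixed point
$\phi_z\cos\theta$. At $z=1$ the linearized fixed point equation is triangular. Its
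only nontrivial diagonal block is $1-(1-\partial_y^2)^{-1}6\sech^2y$, a compact
perturbation of the identity. This block is invertible, because the kernel of
$L_+=-\partial_y^2+1-6\sech^2y$ is spanned by the odd function $\phi'$. The
contraction principle gives a solution $\Phi=\phi_z\cos\theta+O(\eps^{3/2})$ in
$\mathcal X$, holomorphic in $z$ and real for real arguments.

The residual is
\[
r=\eps^3\sum_{3\le n\le10/\eps}(E_n*N_n)\cos n\theta
-\eps^3\sum_{n>10/\eps}N_n\cos n\theta\ .
\]
For $|\im\theta|<\frac12$ the second sum is $O(e^{-5/\eps}e^{-|y|/2})$, and
$5>\alpha$. In the first one we move the integration variable to the line
$\im x=\pm\sigma'/\eps$, according to the sign in $e^{\pm ik_nx}$, with $\sigma'$
slightly smaller than $\sigma$. This gains the factor
$e^{-(\sqrt8\sigma'-\beta\sigma'^2)/\eps}$, up to a power of $\eps$, for
$|\im y|<\sigma-\sigma'$. The bound on $r$ follows, and the Cauchy inequalities
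give the bounds on the derivatives.

Let now $z=1$. The function $\Phi^0$ in \eqref{e.SG} solves the exact equations for
$f_0$. It equals $\phi\cos\theta+O(\eps^2)$, also in strips wider than those of
$\mathcal X$. Convolving its equations with $K_n$ and shifting contours again, we
see that $\Phi^0$ solves \eqref{e.fix} for $f_0$, up to an exponentially small
error in $\mathcal X$. We subtract the two fixed point equations. The higher
harmonics of $\Phi-\Phi^0$ are $O(\eps^{7/2})$, and to the same accuracy the first
one is
\[
-\tfrac58\big(g-\tfrac3{10}\big)\eps^2L_+^{-1}\phi^5\ .
\]
Since $L_+\big[(2-\sech^2y)\phi\big]=-\frac{27}{32}\phi^5$, we obtain
\eqref{e.diff}. \hfill$\square$

\subsection{Proof of Proposition \ref{p.res}}

\paragraph{Reduction to a system of ODEs.}
We take the Fourier-Laplace transform in $t$ and group the frequencies as
\[
\lambda_n=\mu+n\omega\ ,\qquad n\in2\mathbb Z+1\ ,\qquad
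|\re\mu|\le\omega\ ,\qquad\im\mu=\eta\ .
\]
Write $W=\eps^{-2}V=\sum_{j\text{ even}}W_j(y)e^{-ij\omega t}$. The coefficients
$W_j=W_{-j}$ are real. For fixed $\mu$, the coefficients $w_n(y)$ of
$e^{-i\lambda_nt}$ satisfy
\begin{equation}\label{e.ode}
-w_n''+\kappa_n^2w_n=S_n:=\sum_jW_jw_{n-j}+F_n\ ,\qquad
\kappa_n^2=\frac{1-\lambda_n^2}{\eps^2}\ ,\qquad\re\kappa_n\ge0\ ,
\end{equation}
with $F=\eps^{-2}\cL w$. Discarding a null set of $\mu$ when $\eta=0$, we have
$\kappa_n\ne0$. By compact support, or by square integrability if $\eta>0$,
\begin{equation}\label{e.LS}
w_n=\frac{e^{-\kappa_n|y|}}{2\kappa_n}*S_n\ .
\end{equation}
Let $O_z$, $O_v$ be the coefficients of $e^{-i\mu t}$ in $o_z$, $o_v$. We prove that,
uniformly in $\mu$,
\begin{equation}\label{e.fiber}
|w|_*:=\sup_y\frac{|w(y)|_{\ell^2}}{\langle y\rangle}
\lesssim\eps^{-2}\Big(\int|F|_{\ell^2}\,dy+|O_z|+|O_v|\Big)\ .
\end{equation}
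This is the statement for Floquet solutions. The other one follows by integration
in $\mu$, using Plancherel's theorem and Minkowski's inequality. By complex
conjugation we may assume $\re\mu\ge0$.

Suppose \eqref{e.fiber} fails. Then there is a sequence with $\eps\to0$ and
$|w|_*=1$, along which the bracket in \eqref{e.fiber} is $o(\eps^2)$. The sources
$S$ are bounded and tight in $L^1\ell^2$. Put $\Lambda=\mu/(1-\omega)$. Then
\[
\kappa_1^2=(1-\Lambda)\frac{1+\omega+\mu}{1+\omega}\ ,\qquad
\kappa_{-1}^2=(1+\Lambda)\frac{1+\omega-\mu}{1+\omega}\ ,\qquad
|\kappa_n|\gtrsim\eps^{-1}\quad(|n|\ge3)\ .
\]
By \eqref{e.LS}, the components with $|n|\ge3$ tend to zero uniformly in $\ell^2$.
If $|\Lambda|\to\infty$ so do the other two, which is impossible. So we may assume
$\Lambda\to\Lambda_*$, $\kappa_1\to\kappa$ and $\kappa_{-1}\to\kappa'$, where
$\kappa^2=1-\Lambda_*$ and $\kappa'^2=1+\Lambda_*$.

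Since $|w_n'|\le\frac12\int|S_n|$, a subsequence of $(w_1,w_{-1})$ converges
locally uniformly to some $(a,c)$. The limit is not zero. Otherwise $S\to0$ in
$L^1\ell^2$, and the same derivative bound gives $|w|_*\to0$. Write $s=\sech y$ and
$h=\tanh y$. As $W\to8s^2\cos^2\omega t$, the limit solves the linearized cubic NLS
\begin{equation}\label{e.nls}
-a''+\kappa^2a=s^2(4a+2c)\ ,\qquad-c''+\kappa'^2c=s^2(2a+4c)\ .
\end{equation}
Moreover $c$ is bounded, and $a'\pm\kappa a\to0$ as $y\to\pm\infty$. The latter
follows from the identity
$w_1'+\kappa_1w_1=\int_y^\infty e^{-\kappa_1(y'-y)}S_1(y')\,dy'$ and its mirror
image.

\paragraph{The case $\Lambda_*\ne0,1$.}
System \eqref{e.nls} has the explicit solutions \cite{Ka}
\[
Y_\pm=e^{\mp\kappa y}\big((\kappa\pm h)^2,-s^2\big)\ ,\qquad
\tilde Y_\pm=e^{\mp\kappa'y}\big(-s^2,(\kappa'\pm h)^2\big)\ .
\]
Here $\kappa\ne0,1$, $\kappa'\ne1$, $\re\kappa'\ge1$ and $\re\kappa'\ge\re\kappa$.
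Consider a linear combination satisfying the conditions at infinity. Its second
component is bounded, so the coefficients of $\tilde Y_\pm$ vanish. For $Y_-$ one
has $a'+\kappa a\sim2\kappa(\kappa-1)^2e^{\kappa y}$ as $y\to+\infty$, while for
$Y_+$ this expression tends to zero. So the coefficient of $Y_-$ vanishes, and by
symmetry so does that of $Y_+$. This argument also shows that the four solutions
are independent. Hence $(a,c)=0$, a contradiction.

\paragraph{The case $\Lambda_*=0$.}
Now \eqref{e.nls} decouples, and its bounded solutions are given by
$a-c\in\mathbb C\phi$ and $a+c\in\mathbb C\phi'$. To leading order, the first
components of $\bZ_z$ and $\bZ_v$ are $\eps\,\partial_z\phi_z\cos\omega t$ and
$y\phi\sin\omega t$, and the second components are their time derivatives.
Therefore
\[
O_z\to-i\int(a-c)\,\partial_z\phi_z\big|_{z=1}\,dy\ ,\qquad
\eps O_v\to-\int(a+c)\,y\phi\,dy\ .
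\]
Both limits are zero, whereas $\int\phi\,\partial_z\phi_z\ne0$ and
$\int y\phi\phi'\ne0$. Again $(a,c)=0$.

\paragraph{The case $\Lambda_*=1$.}
Here $\kappa=0$ and $Y_+=Y_-=R^0:=(h^2,-s^2)$. A fourth solution is
$\partial_\kappa Y_+$, for which $a'$ has a nonzero limit. Hence $(a,c)=dR^0$ with
$d\ne0$. This is the threshold resonance of the cubic NLS, and we have to go to the
next order.

Let $W^0=\eps^{-2}f_0'(\eps\Phi^0)$. The sine-Gordon equation linearized at its
Breather has the exact solution
\begin{equation}\label{e.R}
R=\frac{e^{-it}}{1+q^2}\Big[1-\frac{s^2\cos\theta}{2\omega^2}
\big((1+\omega)^2e^{i\theta}+(1-\omega)^2e^{-i\theta}\big)\Big]\ ,\qquad
\theta=\omega t\ ,
\end{equation}
with $q$ as in \eqref{e.SG}. It comes from Hirota's three soliton formula
\cite{Hi},
\[
\tan\frac{\sqrt6\,u}4=\frac{e_1+e_2+e_3+a_{12}a_{13}a_{23}\,e_1e_2e_3}
{1+a_{12}e_1e_2+a_{13}e_1e_3+a_{23}e_2e_3}\ .
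\]
One takes $e_{1,2}=(\eps/\omega)e^{\eps x\pm i\theta}$ and $e_3=\vartheta e^{-it}$,
for which $a_{12}=\omega^2/\eps^2$ and
$a_{13}=1/a_{23}=(1+\omega)/(1-\omega)$, and differentiates at $\vartheta=0$.

Write $R=\sum_nR_n(y)e^{-i(1-\omega+n\omega)t}$. The $R_n$ solve \eqref{e.ode} with
$F=0$, with $W^0$ in place of $W$, and with $\mu=1-\omega$. Call $\kappa_{0,n}$ the
corresponding exponents, so that $\kappa_{0,1}=0$. The functions
$\tilde R_n=R_n-\delta_{n1}$ decay exponentially in $y$ and in $n$, uniformly in
$\eps$. As $\eps\to0$ we have $(R_1,R_{-1})\to R^0$, and the other components tend
to zero.

We multiply \eqref{e.ode} by $\tilde R_n$, sum over $n$ and integrate by parts.
With $(R,w)=\sum_n\int R_nw_n$, this gives
\begin{equation}\label{e.green}
\int S_1+\sum_n(\kappa_n^2-\kappa_{0,n}^2)\int\tilde R_nw_n
=\big(R,(W-W^0)w\big)+(R,F)\ .
\end{equation}
The last term is $o(\eps^2)$. The sum is $O(|\kappa_1|^2)$, because
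$|\kappa_n^2-\kappa_{0,n}^2|\lesssim|n|\,|1-\Lambda|$. By \eqref{e.LS},
\[
\int S_1=2\kappa_1w_1(0)+\int\big(1-e^{-\kappa_1|y|}\big)S_1
=\kappa_1\Big(2a(0)-\int|y|\,a''\Big)+o(|\kappa_1|+\eps^2)\ ,
\]
and the bracket equals $2d$, since $a=dh^2$. Next, by \eqref{e.diff},
\[
\frac{W-W^0}{\eps^2}\longrightarrow\frac{320}{27}\Big(g-\frac3{10}\Big)
\big[s^2(2-s^2)\cos^2\theta-3s^4\cos^4\theta\big]\ .
\]
The square bracket has Fourier coefficients $s^2-\frac{13}8s^4$ at $j=0$ and
$\frac12s^2-s^4$ at $j=\pm2$. Its quadratic form on $R^0$ is therefore
\[
\int\Big[\big(s^2-\tfrac{13}8s^4\big)(h^4+s^4)-2\big(\tfrac12s^2-s^4\big)h^2s^2\Big]
=\int\Big[s^2-\tfrac{37}8s^4+\tfrac{33}4s^6-\tfrac{21}4s^8\Big]=-\frac16\ .
\]
We used that the integrals of $s^2$, $s^4$, $s^6$, $s^8$ are $2$, $\frac43$,
$\frac{16}{15}$, $\frac{32}{35}$. Dividing \eqref{e.green} by $d$, we arrive at
\[
2\kappa_1+\frac{160}{81}\Big(g-\frac3{10}\Big)\eps^2=o\big(|\kappa_1|+\eps^2\big)\ .
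\]
This is impossible, since $\re\kappa_1\ge0$ and $g>3/10$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{B96} D.~Bambusi, Exponential stability of breathers in Hamiltonian networks
of weakly coupled oscillators, \emph{Nonlinearity} 9 (1996), 433--457.

\bibitem{B13} D.~Bambusi, Asymptotic stability of breathers in some Hamiltonian
networks of weakly coupled oscillators, \emph{Comm. Math. Phys.} 324 (2013),
515--547.

\bibitem{CM} S.~Cuccagna, M.~Maeda, The asymptotic stability on the line of ground
states of the pure power NLS with $0<|p-3|\ll1$, \emph{J. Funct. Anal.} 288 (2025).

\bibitem{GGSZ} O.~M.~L.~Gomide, M.~Guardia, T.~M.~Seara, C.~Zeng, On small breathers
of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting,
\emph{Invent. Math.} 240 (2025).

\bibitem{GS} M.~D.~Groves, G.~Schneider, Modulating pulse solutions for a class of
nonlinear wave equations, \emph{Comm. Math. Phys.} 219 (2001), 489--522.

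\bibitem{Hi} R.~Hirota, Exact solution of the sine-Gordon equation for multiple
collisions of solitons, \emph{J. Phys. Soc. Japan} 33 (1972), 1459--1463.

\bibitem{Ka} D.~J.~Kaup, Perturbation theory for solitons in optical fibers,
\emph{Phys. Rev. A} 42 (1990), 5689--5694.

\bibitem{KSM} P.~Kirrmann, G.~Schneider, A.~Mielke, The validity of modulation
equations for extended systems with cubic nonlinearities, \emph{Proc. Roy. Soc.
Edinburgh Sect. A} 122 (1992), 85--91.

\bibitem{KM} M.~Kowalczyk, Y.~Martel, Asymptotic analysis of small energy breathers
for the nonlinear Klein-Gordon equation, arXiv:2511.20553.

\bibitem{KMM} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, Soliton dynamics for the 1D NLKG
equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math.
Soc.} 24 (2022), 2133--2167.

\bibitem{Lu} N.~Lu, Small generalized breathers with exponentially small tails for
Klein-Gordon equations, \emph{J. Differential Equations} 256 (2014), 745--770.

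\bibitem{MA} R.~S.~MacKay, S.~Aubry, Proof of existence of breathers for
time-reversible or Hamiltonian networks of weakly coupled oscillators,
\emph{Nonlinearity} 7 (1994), 1623--1643.

\bibitem{Ma} Y.~Martel, Asymptotic stability of solitary waves for the 1D
cubic-quintic Schr\"odinger equation with no internal mode, \emph{Probab. Math.
Phys.} 3 (2022), 839--867.

\bibitem{MP} C.~Mu\~noz, J.~M.~Palacios, Nonlinear stability of 2-solitons of the
sine-Gordon equation in the energy space, \emph{Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 36 (2019), 977--1034.

\bibitem{PP} S.~Paleari, T.~Penati, Long time stability of small amplitude Breathers
in a mixed FPU-KG model, \emph{Z. Angew. Math. Phys.} 67 (2016), 148.

\bibitem{PKA} D.~E.~Pelinovsky, Yu.~S.~Kivshar, V.~V.~Afanasjev, Internal modes of
envelope solitons, \emph{Physica D} 116 (1998), 121--142.

\bibitem{SK} H.~Segur, M.~D.~Kruskal, Nonexistence of small-amplitude breather
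solutions in $\phi^4$ theory, \emph{Phys. Rev. Lett.} 58 (1987), 747--750.

\end{thebibliography}

\end{document}
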